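# Dirichlet and Neumann eigenvalues without convexity: the Levine–Weinberger inequality and the sharp exponential shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\lambda_k$ and $\mu_k$ be the Dirichlet and Neumann eigenvalues of a bounded domain in $\mathbb R^d$. Levine and Weinberger proved $\mu_{k+d}\le\lambda_k$ for convex domains, and this is conjectured for all domains. We prove the conjecture for all $d\ge13$, and for all but finitely many pairs $(d,k)$ with $d\ge3$. We also prove Filonov's conjecture that the index shift can be taken exponentially large in $d$, and we find the exact rate. The largest shift valid for all domains and all $k$ is $e^{(\alpha+o(1))d}$, where $\alpha=\sqrt2\log(1+\sqrt2)-\log2$ is the rate of the ball.

## 1. Introduction

A *domain* is a nonempty bounded open set $\Omega\subset\mathbb R^d$, $d\ge2$, for which the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact. Let $0<\lambda_1\le\lambda_2\le\cdots$ and $0=\mu_1\le\mu_2\le\cdots$ be its Dirichlet and Neumann Laplace eigenvalues. We ask how large a shift $m$ is possible in $\mu_{k+m}\le\lambda_k$.

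### Previous results

* **All domains.** Friedlander [Fr] and Filonov [F1] proved $\mu_{k+1}<\lambda_k$. To our knowledge, no larger shift valid for all domains and all $k$ was known in any dimension.
* **The shift $d$.** Payne [P] for $d=2$, and Levine and Weinberger [LW] in general, proved $\mu_{k+d}\le\lambda_k$ for convex domains. Convexity is conjectured to be unnecessary; see [BLP] and [LMP, Conjecture 3.2.42]. Rohleder [R] proved this for simply connected planar Lipschitz domains. The inequality $\mu_3<\lambda_1$ is due to Tang and Zhang [TZ] for planar Lipschitz domains, and to Filonov [F3] for $d\ge3$.
* **Large $d$.** Filonov [F2] obtained the shift $c(e/2)^d$ when $k=1$ or when $\Omega$ is convex. He conjectured a shift $C_*e^{\alpha_*d}$ for all domains and all $k$ [F2, Conjecture 1.5]. He also showed [F2, Theorem 1.6] that the ball has $\exp(\alpha d+O(d^{1/3}))$ Neumann eigenvalues not exceeding $\lambda_1$, where
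$$\alpha=\sqrt2\log(1+\sqrt2)-\log2=0.553\ldots$$
* **Large $k$.** Freitas and Gama [FG], using Safarov and Filonov [SF], obtained the shift $\lfloor C_\Omega k^{1-3/d}\rfloor$ for Lipschitz domains with $d\ge4$. The constant depends on $\Omega$. They conjectured the shift $\lfloor c_dk^{1-1/d}\rfloor$, and proved a shift of this order for $k\ge k_*(\Omega)$ under a non-periodicity condition on billiards.

### New results

Let $\omega_d$ be the volume of the unit ball. For $\lambda>0$ put
$$N(\lambda)=\#\{j:\mu_j<\lambda\},\qquad D(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad W(\lambda)=\frac{\omega_d|\Omega|\lambda^{d/2}}{(2\pi)^d}.$$
If $N(\lambda_k)-D(\lambda_k)\ge m$, then $\mu_{k+m}<\lambda_k$.

**Theorem 1.** *Let $d\ge13$. For every domain and every $k\ge1$,*
$$\mu_{k+d}<\lambda_k .$$
*Moreover, for every $\lambda>0$,*
$$N-D\ge\tfrac25\,W N^{-4/(d-1)}\qquad\text{and}\qquad N-D\ge\tfrac18\,N^{1-4/(d-1)}.\tag{1}$$

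Let $\Psi_*(d)$ be the largest $m$ such that $\mu_{k+m}\le\lambda_k$ for all domains in $\mathbb R^d$ and all $k$.

**Theorem 2.** *There is an absolute constant $C$ such that $\Psi_*(d)\ge\exp(\alpha d-Cd^{2/3})$ for all $d\ge2$. Consequently*
$$\lim_{d\to\infty}\frac{\log\Psi_*(d)}d=\alpha .$$

Thus Filonov's conjecture holds with every $\alpha_*<\alpha$, and with no $\alpha_*>\alpha$. The base $e^\alpha\approx1.739$ improves on $e/2\approx1.359$ even for convex domains and $k=1$, and it is optimal there too.

**Theorem 3.** *Let $\beta_3=1/10$ and $\beta_d=1-3/d$ for $d\ge4$. For each $d\ge3$ there is $c_d>0$, depending only on $d$, such that for every domain and every $k\ge1$,*
$$\mu_{k+\lceil c_dk^{\beta_d}\rceil}<\lambda_k .$$

Theorems 1 and 3 give the following.

**Corollary.** *For all but finitely many pairs $(d,k)$ with $d\ge3$, the inequality $\mu_{k+d}<\lambda_k$ holds for every domain in $\mathbb R^d$.*

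We do not settle the remaining pairs with $3\le d\le12$, the multiply connected planar case, the endpoint $\alpha_*=\alpha$, or the exponent $1-1/d$.

### Method

As in [SF, S, F2], we bound $N-D$ below by the number of positive eigenvalues of an operator $T$ built from plane waves. Earlier lower bounds for its positive part depend on the geometry of $\Omega$. Our main observation is that the positive part can be bounded below *in terms of $N$ alone* (Proposition 6). Theorem 2 also needs a sharp entropy inequality for mixtures of Gaussian wave packets. Theorem 3 uses Fourier restriction theory.

## 2. Plane-wave operators

By scaling we fix $\lambda=1$. We write $N,D,W$ for the values at $1$, and
$$n=N-D,\qquad V=|\Omega|,\qquad \chi=1_\Omega,\qquad \widehat U(\theta)=\int e^{-ix\cdot\theta}U(x)\,dx .$$
Note that $N\ge1$. The Berezin–Li–Yau inequality [LY] gives
$$D\le(1+2/d)^{d/2}W\le eW.\tag{2}$$
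For an operator $X$, $\|X\|_t$ is the Schatten norm, $\|X\|_\infty$ is the operator norm, and $X_+$ is the positive part when $X$ is self-adjoint.

For a probability measure $\nu$ on $\mathbb R^d$, put $\mathcal E_\nu f(x)=\int e^{ix\cdot\xi}f(\xi)\,d\nu(\xi)$. Let $A_\nu$ be the operator on $L^2(\nu)$ with kernel $V^{-1}\widehat\chi(\xi-\eta)$. Then
$$\langle A_\nu f,f\rangle=\frac1V\int_\Omega|\mathcal E_\nu f|^2,\qquad A_\nu\ge0,\qquad \operatorname{tr}A_\nu=1 .$$
If $\nu$ is supported on the unit sphere, put $T_\nu=A_\nu-\sum_l\xi_lA_\nu\xi_l$. This operator is trace class and has trace zero. Its kernel is $\frac1{2V}|\xi-\eta|^2\widehat\chi(\xi-\eta)$, and
$$\langle T_\nu f,f\rangle=\frac1V\int_\Omega\big(|\mathcal E_\nu f|^2-|\nabla\mathcal E_\nu f|^2\big).$$

The next two lemmas are versions of the arguments of Filonov [F1, SF] and Kröger [K].

**Lemma 4.** *$T_\nu$ has at most $n$ positive eigenvalues.*

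*Proof.* Let $q(u)=\int_\Omega(|\nabla u|^2-|u|^2)$. Take $r$ orthonormal eigenvectors of $T_\nu$ with positive eigenvalues. Their images under $\mathcal E_\nu$ span an $r$-dimensional space $F$ of solutions of $-\Delta v=v$, on which $q$ is negative definite. Let $H$ be the span of the Dirichlet eigenfunctions with eigenvalue at most $1$. Let $Z$ be the Neumann eigenspace for the eigenvalue $1$, possibly trivial.

The spaces $F,H,Z$ are mutually $q$-orthogonal, so $q\le0$ on their sum. The sum is direct. Indeed, if $v+u+z=0$, pairing with $v$ gives $q(v)=0$, so $v=0$. Then $u\in H_0^1\cap Z$. Its extension by zero is a compactly supported solution of $-\Delta u=u$ in $\mathbb R^d$, so $u=0$. The min–max principle now gives $N+\dim Z\ge r+D+\dim Z$. ∎

Let $\sigma$ be the uniform probability measure on the unit sphere. Since $T_\sigma\ne0$ has trace zero, Lemma 4 gives $n\ge1$.

**Lemma 5.** *For every probability measure $\nu$ and every $c\in\mathbb R^d$, the sum of the $N$ largest eigenvalues of $A_\nu$ is at least $1-\int|\xi-c|^2d\nu$.*

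*Proof.* Translating $\nu$ does not change the spectrum of $A_\nu$, so assume $c=0$. Let $e_\xi=V^{-1/2}e^{ix\cdot\xi}\in L^2(\Omega)$. The operator $A_\nu$ has the same nonzero eigenvalues as
$$K_\nu=\int|e_\xi\rangle\langle e_\xi|\,d\nu(\xi).$$
Let $\Pi$ be the Neumann spectral projection for $[0,1)$, which has rank $N$. Then $|\xi|^2=\|\nabla e_\xi\|^2\ge1-\|\Pi e_\xi\|^2$. Hence $\operatorname{tr}\Pi K_\nu\ge1-\int|\xi|^2d\nu$. ∎

We record two more facts. Let $M_y$ be multiplication by $e^{-iy\cdot\xi}$ on $L^2(\nu)$. For $g\in L^1(\mathbb R^d)$ put
$$g\star X=\int g(y)M_yXM_y^*\,dy .$$
This multiplies the kernel of $X$ by $\widehat g(\xi-\eta)$, and $\|g\star X\|_1\le\|g\|_{L^1}\|X\|_1$.

Under $\sigma\otimes\sigma$, the variable $u=\xi\cdot\eta$ has density $\gamma_d(1-u^2)^{(d-3)/2}$, where
$$\gamma_d=\frac{\Gamma(d/2)}{\sqrt\pi\,\Gamma((d-1)/2)}\le\sqrt{\frac d{2\pi}} .$$
Substituting $|\xi-\eta|^2=2-2u$ and using rotation invariance gives
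$$\iint F(\xi-\eta)\,d\sigma\,d\sigma=\frac{\gamma_d}{d\omega_d}\int_{|\theta|<2}F(\theta)\Big(1-\frac{|\theta|^2}4\Big)^{\frac{d-3}2}\frac{d\theta}{|\theta|}.\tag{3}$$

## 3. Proof of Theorem 1

### 3.1 The positive part of $T_\sigma$

**Proposition 6.** *For $d\ge3$ and every domain,*
$$\operatorname{tr}(T_\sigma)_+\ge\frac{d+1}4\,\big(N\,(d+1)!\big)^{-2/(d-1)} .$$

*Proof.* **Step 1: on a cap, $A_\nu$ is concentrated on $N$ dimensions.** Put
$$h=\frac1{\sqrt2}-\frac{2-\sqrt2}{d-1}\in(0,1),\qquad s=\sqrt{1-h^2}.$$
Let $\nu$ be the law of $\xi=(\xi',\sqrt{1-|\xi'|^2})$, where $\xi'$ is uniform in the ball of radius $s$ in $\mathbb R^{d-1}$. By concavity of the square root, $\xi_d\ge1-(1-h)|\xi'|^2/s^2$. Therefore
$$\int\xi_d\,d\nu\ge1-(1-h)\frac{d-1}{d+1}=\frac1{\sqrt2}.$$
For $c=\int\xi\,d\nu$ we get $\int|\xi-c|^2d\nu=1-|c|^2\le\frac12$. By Lemma 5 there is an orthogonal projection $P$ of rank $N$ with $\operatorname{tr}PA_\nu\ge\frac12$.

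**Step 2: averaging over translations destroys the concentration.** Let $p$ be the uniform probability density on the ball $|y|<R$ in $\mathbb R^d$. By Plancherel's theorem, the integral of $|\mathcal E_\nu f|^2$ over each hyperplane $x_d=\text{const}$ equals
$$\frac{(2\pi)^{d-1}}{\omega_{d-1}s^{d-1}}\|f\|^2 .$$
A ball of radius $R$ lies in a slab of width $2R$, and $\omega_{d-1}\omega_d=2(2\pi)^{d-1}/d!$. Hence
$$\langle(p\star A_\nu)f,f\rangle=\frac1V\int_\Omega\int p(y)|\mathcal E_\nu f(x+y)|^2\,dy\,dx\le\frac{d!}{(sR)^{d-1}}\|f\|^2 .$$
Choose $R$ by $(sR)^{d-1}=N(d+1)!$. Then
$$\operatorname{tr}P(A_\nu-p\star A_\nu)\ge\frac12-\frac1{d+1}=\frac{d-1}{2(d+1)}.\tag{4}$$

**Step 3: the difference is an average of conjugates of $T_\nu$.** Put
$$g(y)=\frac2{d\omega_d}\int_{|y|}^R\big(r^{1-d}-rR^{-d}\big)\,dr\quad\text{for }|y|<R,$$
and $g=0$ elsewhere. Then
$$g\ge0,\qquad \int g=\frac{R^2}{d+2},\qquad -\tfrac12\Delta g=\delta_0-p .$$
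Thus $1-\widehat p(\theta)=\frac12|\theta|^2\widehat g(\theta)$. Comparing kernels gives
$$A_\nu-p\star A_\nu=g\star T_\nu .$$
Since $\operatorname{tr}(PM_yT_\nu M_y^*)\le\operatorname{tr}(T_\nu)_+$ for every $y$, (4) yields
$$\operatorname{tr}(T_\nu)_+\ge\frac{(d+2)(d-1)s^2}{2(d+1)}\big(N(d+1)!\big)^{-2/(d-1)} .$$
The prefactor is at least $(d+1)/4$, because
$$2s^2(d-1)=d+4\sqrt2-5-\frac{2(2-\sqrt2)^2}{d-1}>d+0.3>\frac{(d+1)^2}{d+2}.$$
So the asserted bound holds for $\operatorname{tr}(T_\nu)_+$. The same argument applies to every rotation of $\nu$.

**Step 4: averaging over caps.** Write $d\nu=w\,d\sigma$, where $w$ is bounded. The operator $T_\nu$ has the same nonzero eigenvalues as $\sqrt w\,T_\sigma\sqrt w$, and
$$\sqrt w\,T_\sigma\sqrt w\le\sqrt w\,(T_\sigma)_+\sqrt w .$$
Hence $\operatorname{tr}(T_\nu)_+\le\operatorname{tr}\big(w(T_\sigma)_+\big)$. Now average over all rotations of $\nu$. The average of the rotated densities $w$ is $1$, which proves the proposition. ∎

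### 3.2 Proof of (1)

Let $d\ge13$. We first check that
$$(d+1)!\le\big(0.37\,d(d+1)\big)^{(d-1)/2}.$$
For $d=13$ this holds because $14!<67^6$. When $d$ increases by one, the right side is multiplied by
$$\sqrt{0.37(d+1)(d+2)}\,(1+2/d)^{(d-1)/2}\ge0.6(d+1)(2-1/d)\ge d+2 .$$
Proposition 6 therefore gives
$$\operatorname{tr}(T_\sigma)_+\ge\frac{N^{-2/(d-1)}}{1.48\,d}.\tag{5}$$

Next we use (3) and $\int|\widehat\chi|^2=(2\pi)^dV$. With $y=|\theta|^2/4$,
$$\|T_\sigma\|_2^2\le\frac{\gamma_d}{dW}\max_{0\le y\le1}2y^{3/2}(1-y)^{\frac{d-3}2}\le\frac{6\sqrt3}{\sqrt{2\pi}}\,\frac{(1-3/d)^{(d-3)/2}}{d^2W}\le\frac{1.12}{d^2W}.\tag{6}$$
Here the maximum is attained at $y=3/d$. The quantity $(1-3/d)^{(d-3)/2}$ decreases in $d$, so it is at most $(10/13)^5<0.2694$.

By Lemma 4 and Cauchy–Schwarz, $(\operatorname{tr}(T_\sigma)_+)^2\le n\|T_\sigma\|_2^2$. Since $1.48^2\cdot1.12<5/2$, (5) and (6) give the first inequality in (1). The second follows from the first and (2):
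$$N=n+D\le n+eW\le(1+5e/2)\,nN^{4/(d-1)}\le8nN^{4/(d-1)} .$$

### 3.3 Proof that $\mu_{k+d}<\lambda_k$

It suffices to show that $D\ge1$ implies $n\ge d$. Let $j_a$ be the first positive zero of the Bessel function $J_a$, and put
$$W_d=\frac{(j_{d/2-1}/2)^d}{\Gamma(d/2+1)^2}.$$
The Faber–Krahn inequality says that $W\ge W_d$ if $D\ge1$. The Krahn–Szegő inequality says that $W\ge2W_d$ if $D\ge2$. See [F2, §2] for both.

We claim that $W_d\ge12(d-1)$ for $d\ge13$. The function $j_a-a$ is positive and concave on $[0,\infty)$ [E], hence nondecreasing. Since $j_{11/2}=9.3558\ldots$, we get $j_{d/2-1}\ge(d+5.7)/2$. So
$$W_d\ge w_d:=\frac{((d+5.7)/4)^d}{\Gamma(d/2+1)^2},\qquad w_{13}=145.5\ldots>144 .$$
The inequalities $\Gamma(x+\frac12)^2\le x\Gamma(x)^2$, $\log(1+1/x)\ge1/(x+1)$ and $e^x\ge ex$ give
$$\frac{w_{d+1}}{w_d}\ge\frac{d+6.7}{2(d+2)}\,e^{d/(d+6.7)}\ge\frac{ed}{2(d+2)}\ge\frac d{d-1}.$$
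The claim follows by induction.

Put $m=d-1\ge12$, and suppose that $n\le m$.

If $D=1$, then $N\le m+1$ and $W\ge12m$. By (1),
$$n\ge4.8\,m\,(m+1)^{-4/m}\ge4.8\,m\cdot13^{-1/3}>m .$$

If $D\ge2$, then $W\ge24m$ and $N\le eW+m\le3W$. By (1),
$$n\ge\tfrac25W(3W)^{-4/m}\ge9.6\,m\,(72m)^{-4/m}\ge9.6\,m\cdot864^{-1/3}>m,$$
because $9.6^3>884$.

Both cases contradict $n\le m$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

By (1), it remains to bound $N$ from below when $\lambda_1\le1$. We apply Lemma 5 to a Gaussian $\nu$, and show that the trace of $A_\nu$ is spread over at least $e^{(\alpha-o(1))d}$ eigenvalues.

### 4.1 Gaussian wave packets

Let $\kappa_x(z)=(2/\pi)^{d/4}e^{-|z-x|^2}\in L^2(\mathbb R^d)$, so that $\langle\kappa_x,\kappa_y\rangle=e^{-|x-y|^2/2}$. For a random vector $X$ put
$$\rho_X=\mathbb E\,|\kappa_X\rangle\langle\kappa_X| .$$
This is a positive operator of trace one. Write
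$$S(\rho)=-\operatorname{tr}\rho\log\rho,\qquad S(\rho\,\|\,\rho')=\operatorname{tr}\rho(\log\rho-\log\rho').$$
The relative entropy $S(\cdot\|\cdot)$ is nonnegative, jointly convex and lower semicontinuous in trace norm [OP]. In particular it satisfies Jensen's inequality.

For $v>0$ put $r=\sqrt{v+1/4}$ and
$$G(v)=(r+\tfrac12)\log(r+\tfrac12)-(r-\tfrac12)\log(r-\tfrac12).$$
Then $G(0+)=0$, $G(1/4)=\alpha$, and
$$G'(v)=\frac1{2r}\log\frac{r+1/2}{r-1/2}=\frac12\int_0^1\frac{du}{v+u(1-u)} .$$
So $vG'(v)$ increases from $0$ to $1/2$. In particular,
$$G(tv)\ge G(v)+\tfrac12\log t\qquad(0<t\le1).\tag{7}$$

Let $\tau_{v,y}$ be $\rho_X$ for a Gaussian $X$ with mean $y$ and covariance $vI$. Its kernel is proportional to
$$\exp\Big(-\frac{|z-z'|^2}2-\frac{|z+z'-2y|^2}{8r^2}\Big).$$
By Mehler's formula,
$$\tau_{v,y}=(1-q)^dq^{\mathcal N},\qquad q=\frac{r-1/2}{r+1/2},\qquad \mathcal N=\tfrac12\big(-r\Delta+r^{-1}|z-y|^2-d\big).$$
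A direct computation gives $\langle\kappa_x,\mathcal N\kappa_x\rangle=d(r-\frac12)+(|x-y|^2-dv)/(2r)$. Hence, for bounded $X$, the entropy $S(\rho_X)$ is finite and
$$S(\rho_X\|\tau_{v,y})=dG(v)+G'(v)\big(\mathbb E|X-y|^2-dv\big)-S(\rho_X).\tag{8}$$

### 4.2 An entropy inequality

The next proposition is in the spirit of the Gaussian optimality theorems for quantum channels [DTG]. Its proof adapts the stochastic approach to the Shannon–Stam inequality [L, EM].

**Proposition 7.** *Let $X$ be uniform on a bounded Borel set of volume $(2\pi ev)^{d/2}>0$. Then $S(\rho_X)\ge dG(v)$.*

*Proof.* Translations act unitarily, so assume $\mathbb EX=0$. The classical relative entropy of $X$ with respect to the centred Gaussian of covariance $vI$ is
$$\mathcal H=\frac{\mathbb E|X|^2-dv}{2v}.$$
By (8), we must prove
$$S(\rho_X\|\tau_{v,0})\le2vG'(v)\,\mathcal H.\tag{9}$$

Let $X_t=(t/v)X+b_t$, where $b$ is an independent Brownian bridge on $[0,v]$. Let $\mathcal F_t$ be the filtration generated by $(X_t)$. For $t<v$ put
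$$y_t=\mathbb E[X\mid\mathcal F_t],\qquad u_t=\frac{y_t-X_t}{v-t}.$$
The process $u_t$ is Föllmer's drift. We use its standard properties [L, EM]:

* $B_t=X_t-\int_0^tu_s\,ds$ is an $\mathcal F_t$-Brownian motion;
* $(u_t)_{t<v}$ is a continuous martingale with $u_0=0$ and $k(t):=\mathbb E|u_t|^2<\infty$;
* $2\mathcal H=\int_0^vk(t)\,dt=\int_0^v(v-t)\,dk(t)$.

Integration by parts gives
$$Z_t:=y_t-B_t=(v-t)u_t+\int_0^tu_s\,ds=\int_0^t(v-s)\,du_s .$$
Put
$$\rho_t=\mathbb E\big[\,|\kappa_X\rangle\langle\kappa_X|\ \big|\ \mathcal F_t\big],\qquad \delta(t)=\mathbb E\,S(\rho_t\|\tau_{v-t,y_t}).$$
For $t<t'<v$ we have
$$\rho_t=\mathbb E[\rho_{t'}\mid\mathcal F_t],\qquad \tau_{v-t,y_t}=\mathbb E[\tau_{v-t',\,y_t+B_{t'}-B_t}\mid\mathcal F_t].$$
Apply Jensen's inequality, and then apply (8) to the conditional law of $X$ given $\mathcal F_{t'}$, whose mean is $y_{t'}$. This gives
$$\begin{aligned}\delta(t)&\le\mathbb E\,S(\rho_{t'}\|\tau_{v-t',\,y_t+B_{t'}-B_t})\\&=\delta(t')+G'(v-t')\,\mathbb E|Z_{t'}-Z_t|^2\\&=\delta(t')+G'(v-t')\int_t^{t'}(v-s)^2\,dk(s).\end{aligned}$$
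Sum over a partition of $[0,t]$ and let its mesh tend to zero. Since $vG'(v)$ is increasing,
$$\delta(0)\le\delta(t)+\int_0^tG'(v-s)(v-s)^2\,dk(s)\le\delta(t)+2vG'(v)\,\mathcal H .$$
Finally, $\mathbb E|X-y_t|^2\le\mathbb E|X-X_t|^2=O(v-t)$. So (8) gives
$$\delta(t)\le dG(v-t)+G'(v-t)\,O(v-t)\longrightarrow0\qquad(t\to v).$$
Since $\delta(0)=S(\rho_X\|\tau_{v,0})$, this proves (9). ∎

### 4.3 From entropy to eigenvalues

Let $X$ be uniform on a bounded open set $K$ of volume $(2\pi ev)^{d/2}>0$, and let $\rho=\rho_X$. The operator $\rho$ is injective: if the analytic function $x\mapsto\langle f,\kappa_x\rangle$ vanishes on $K$, it vanishes everywhere, and then $f=0$. Let $(e_i)$ be a real orthonormal eigenbasis of $\rho$, with eigenvalues $p_i>0$. Each $e_i=p_i^{-1}\mathbb E[\langle e_i,\kappa_X\rangle\kappa_X]$ is a Schwartz function.

Define a random index $I$ by $\mathbb P(I=i\mid X)=\langle e_i,\kappa_X\rangle^2$, so that $\mathbb P(I=i)=p_i$. Put
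$$Y=-\log p_I,\qquad \varphi(x)=-\sum_i\langle e_i,\kappa_x\rangle^2\log p_i .$$
Then $\varphi(X)=\mathbb E[Y\mid X]$ and $\mathbb EY=S(\rho)<\infty$.

**Lemma 8.** $\mathbb E\,(Y-\varphi(X))^2\le d$.

*Proof.* Let $a_l=z_l+\frac12\partial_{z_l}$. Then $a_l\kappa_x=x_l\kappa_x$ and $[a_l,a_l^*]=1$. The number
$$p_j\langle e_i,a_le_j\rangle=\mathbb E\big[X_l\langle e_i,\kappa_X\rangle\langle e_j,\kappa_X\rangle\big]$$
is symmetric in $i,j$. Let $b_{ij}=b_{ji}$ be the sum of its squares over $l$. Then
$$\sum_{i,j}\frac{b_{ij}}{p_j}=\sum_{l,j}p_j\|a_le_j\|^2=\mathbb E|X|^2,\qquad \sum_{i,j}\frac{b_{ij}p_j}{p_i^2}=\sum_{l,j}p_j\|a_l^*e_j\|^2=\mathbb E|X|^2+d .$$
Subtracting these convergent sums and symmetrizing in $i,j$, we get
$$\sum_{i,j}\frac{b_{ij}}{p_j}\,\frac{(p_i-p_j)^2}{p_ip_j}=d.\tag{10}$$

Fix $t>0$. Let $f_i=\min(-\log p_i,t)-t$ and $F=\sum_if_i|e_i\rangle\langle e_i|$. The operator $F$ has finite rank. The harmonic oscillator $\sum_l(a_l-x_l)^*(a_l-x_l)$ has spectrum $\{0,1,2,\dots\}$, and its kernel is spanned by $\kappa_x$. Therefore
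$$\begin{aligned}\operatorname{Var}(\min(Y,t)\mid X=x)&=\|F\kappa_x\|^2-\langle\kappa_x,F\kappa_x\rangle^2\\&\le\sum_l\|(a_l-x_l)F\kappa_x\|^2=\sum_l\|[a_l,F]\kappa_x\|^2 .\end{aligned}$$
The expectation of the right side is
$$\sum_{l,j}p_j\|[a_l,F]e_j\|^2=\sum_{i,j}\frac{b_{ij}}{p_j}(f_i-f_j)^2 .$$
Since $(f_i-f_j)^2\le\log^2(p_i/p_j)\le(p_i-p_j)^2/(p_ip_j)$, this is at most $d$ by (10). Let $t\to\infty$ and use Fatou's lemma. ∎

**Lemma 9.** *For $0<\varepsilon<1$, the sum of any $N$ eigenvalues of $\rho$ is at most*
$$2\varepsilon+N\varepsilon^{-1}\exp\big(-dG(v)+\sqrt{d/\varepsilon}\,\big).$$

*Proof.* Let $K'=\{x\in K:\varphi(x)<dG(v)+\log\varepsilon\}$. Suppose $|K'|\ge\varepsilon|K|$, and let $X'$ be uniform on $K'$. Nonnegativity of relative entropy, Proposition 7 and (7) give
$$\mathbb E\varphi(X')=-\operatorname{tr}\rho_{X'}\log\rho\ge S(\rho_{X'})\ge dG(\varepsilon^{2/d}v)\ge dG(v)+\log\varepsilon .$$
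This contradicts the definition of $K'$. Hence $\mathbb P(X\in K')<\varepsilon$. By Lemma 8 and Chebyshev's inequality,
$$\mathbb P\big(Y<dG(v)+\log\varepsilon-\sqrt{d/\varepsilon}\,\big)\le2\varepsilon .$$
This says that the eigenvalues exceeding $\varepsilon^{-1}\exp(-dG(v)+\sqrt{d/\varepsilon})$ have sum at most $2\varepsilon$. ∎

### 4.4 Conclusion

Assume $D\ge1$, and let $\phi$ be a normalized first Dirichlet eigenfunction. Jensen's inequality and the Euclidean logarithmic Sobolev inequality [LL, Theorem 8.14] give
$$-\log V\le\int\phi^2\log\phi^2\le\frac d2\log\frac{2\lambda_1}{\pi ed}.$$
Since $\lambda_1\le1$, we get $V^{2/d}\ge\pi ed/2$.

Let $0<\varepsilon<1/3$ and $b=(1-3\varepsilon)/d$. Let $\nu$ be the centred Gaussian with covariance $bI$. The operator $K_\nu$ from Lemma 5 has kernel $V^{-1}e^{-b|x-y|^2/2}$. So it has the same nonzero eigenvalues as $\rho_X$, for $X$ uniform on $K=\sqrt b\,\Omega$. For this set,
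$$v=\frac{bV^{2/d}}{2\pi e}\ge\frac{1-3\varepsilon}4 .$$
By Lemma 5, the $N$ largest eigenvalues have sum at least $3\varepsilon$. Lemma 9 and (7) now give
$$\log N\ge\alpha d+\frac d2\log(1-3\varepsilon)-\sqrt{d/\varepsilon}+2\log\varepsilon .$$
Taking $\varepsilon=d^{-1/3}/6$ yields $\log N\ge\alpha d-Cd^{2/3}$.

For $d\ge13$, the second inequality in (1) then gives $\log n\ge\alpha d-C'd^{2/3}$. For $d\le12$ the same bound follows from $n\ge1$, after increasing $C'$. Applying this at $\lambda=\lambda_k$ proves the lower bound in Theorem 2. The limit follows because the ball gives $\log\Psi_*(d)\le\alpha d+O(d^{1/3})$ by [F2, Theorem 1.6]. ∎

## 5. Proof of Theorem 3

In this section $d\ge3$, and the positive constants $c,c',C$ depend only on $d$. Write $\mathcal E=\mathcal E_\sigma$. For a Schwartz function $U$, let $\operatorname{Op}(U)$ be the operator on $L^2(\sigma)$ with kernel $\widehat U(\xi-\eta)$. Thus
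$$\langle\operatorname{Op}(U)f,g\rangle=\int U\,\mathcal Ef\,\overline{\mathcal Eg}\,dx .$$

We use two restriction theorems.

* **Frank and Sabin** [FS, Theorem 2]: $\|\operatorname{Op}(U)\|_{d+1}\le C\|U\|_{L^{(d+1)/2}}$. Consequently
$$\|\operatorname{Op}(U)\|_{d+1}^{d+1}\le C\|U\|_{L^\infty}^{d-3}\|U\|_{L^2}^4.\tag{11}$$
* **Tao's bilinear theorem** [T, Theorem 1.1 and §9], in its rescaled form for the sphere (see [FLS, Appendix A]). We need it only for $d=3$. Let $5/3<q<2$, and let $r>0$ be sufficiently small. Suppose $f,g$ are supported in subsets of the sphere of diameter at most $r/100$, at mutual distance between $r/4$ and $2r$. Then
$$\|\mathcal Ef\,\mathcal Eg\|_{L^q(\mathbb R^3)}\le C_q\,r^{2-4/q}\|f\|\,\|g\|.\tag{12}$$

Fix $s_0\in(0,\frac12]$. When $d=3$, take it so small that (12) holds for $q=17/10$ and all $r\le4s_0$. Fix a smooth $\psi$ with $0\le\psi\le1$, supported in $\{\frac12\le|\theta|\le2\}$, such that $\sum_{r\in2^{\mathbb Z}}\psi(\theta/r)=1$ for $\theta\ne0$.

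For a spherical cap $Q$ and an operator $X$ on $L^2(\sigma)$, write $X_Q=1_QX1_Q$. Let $s,\varepsilon>0$ with $s+\varepsilon\le1$. Two points at distance at most $s$ lie in every cap of Euclidean diameter $s+\varepsilon$ whose centre is within angle $\varepsilon/2$ of their geodesic midpoint. Suppose $X$ has kernel $F(\xi-\eta)$. Averaging over caps and using (3), we obtain
$$\int_{|\theta|\le s}|F(\theta)|^2\frac{d\theta}{|\theta|}\le C\varepsilon^{1-d}\sup_{\operatorname{diam}Q=s+\varepsilon}\|X_Q\|_2^2.\tag{13}$$

Put $\mathcal T=VT_\sigma$. Each $\mathcal T_Q$ has trace zero and, by Lemma 4, at most $n$ positive eigenvalues. Hence
$$\|\mathcal T_Q\|_1=2\operatorname{tr}(\mathcal T_Q)_+\le2n^{1-1/t}\|\mathcal T_Q\|_t\qquad(1\le t\le\infty).\tag{14}$$
Define
$$H(s)=\sup_{\operatorname{diam}Q=s}\|\mathcal T_Q\|_2,\qquad \Theta=\sup_{\operatorname{diam}Q=s_0}\|\mathcal T_Q\|_1 .$$
We bound $\Theta$ above in terms of $n$, and below in terms of $V$.

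**Lemma 10.** *$\Theta\le Cn^{(d-2)/(d-3)}$ if $d\ge4$, and $\Theta\le Cn^{10/3}$ if $d=3$.*

*Proof.* Let $s_0\le s<s+2\varepsilon\le2s_0$, and let $Q$ have diameter $s$. Choose a smooth cutoff $0\le\zeta\le1$ which equals $1$ for $|\theta|\le s$ and vanishes for $|\theta|\ge s+\varepsilon$, with derivatives of order $j$ bounded by $C_j\varepsilon^{-j}$. Define $U$ by
$$\widehat U=\tfrac12|\theta|^2\zeta\,\widehat\chi .$$
Then $\mathcal T_Q=\operatorname{Op}(U)_Q$. Since $0\le\chi\le1$, we have $\|U\|_{L^\infty}\le C\varepsilon^{-C}$. By (13),
$$\int|\widehat U(\theta)|^2\frac{d\theta}{|\theta|}\le C\varepsilon^{-C}H(s+2\varepsilon)^2.\tag{15}$$

We claim that
$$\|\mathcal T_Q\|_t\le C\varepsilon^{-C}H(s+2\varepsilon)^\gamma,\qquad (t,\gamma)=\begin{cases}\big(d+1,\ \frac4{d+1}\big),&d\ge4,\\[2pt]\big(\infty,\ \frac{14}{17}\big),&d=3.\end{cases}\tag{16}$$
For $d\ge4$ this follows from (11) and (15).

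For $d=3$, write $U=\sum U_r$ over dyadic $r\le4s_0$, where $\widehat U_r=\psi(\theta/r)\widehat U$. Then
$$\|U_r\|_{L^\infty}\le C\varepsilon^{-C}r^2,\qquad \|U_r\|_{L^2}\le C\varepsilon^{-C}r^{1/2}H(s+2\varepsilon).$$
Interpolating these bounds gives
$$\|U_r\|_{L^{17/7}}\le C\varepsilon^{-C}r^{13/17}H(s+2\varepsilon)^{14/17}.$$
Partition the sphere into sets of diameter at most $r/100$, so that each ball of radius $3r$ meets boundedly many of them. The kernel of $\operatorname{Op}(U_r)$ connects only sets at mutual distance between $r/4$ and $2r$. Hölder's inequality, (12) with $q=17/10$, and Cauchy–Schwarz over these pairs give
$$\|\operatorname{Op}(U_r)\|_\infty\le Cr^{-6/17}\|U_r\|_{L^{17/7}}\le C\varepsilon^{-C}r^{7/17}H(s+2\varepsilon)^{14/17}.$$
Summing over $r$ proves (16).

By (14) and Hölder's inequality for singular values, $\|\mathcal T_Q\|_2\le2n^{1/2-1/t}\|\mathcal T_Q\|_t$. With $s_j=(2-2^{-j})s_0$, (16) therefore gives
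$$H(s_j)\le C^{j+1}n^{1/2-1/t}H(s_{j+1})^\gamma\qquad(j\ge0).$$
In both cases $\gamma<1$, and $H(s_j)\le\|\mathcal T\|_2<\infty$. Iterating indefinitely yields
$$H(s_0)\le Cn^{(1/2-1/t)/(1-\gamma)} .$$
The exponent equals $\frac{d-1}{2(d-3)}$ for $d\ge4$, and $\frac{17}6$ for $d=3$. Finally, $\Theta\le2n^{1/2}H(s_0)$ by (14). ∎

**Lemma 11.** *If $N\le2eW$, then $\Theta\ge cV^{(d-2)/d}$.*

*Proof.* For dyadic $r\le s_0/4$, define $\psi_r$ by $\widehat{\psi_r}(\theta)=\psi(\theta/r)$. Put
$$\chi_r=\psi_r*\chi,\qquad m_r=\|\chi_r\|_{L^2}^2,\qquad U=-\tfrac12\Delta\chi_r .$$
Then $\|U\|_{L^\infty}\le Cr^2$ and $\|U\|_{L^2}^2\le Cr^4m_r$. For a cap $Q$ of diameter $s_0$ we have $\operatorname{Op}(U)_Q=\psi_r\star\mathcal T_Q$, so this operator has trace norm at most $C\Theta$.

Use (13) with $s=\varepsilon=s_0/2$, then the Hölder inequality $\|X\|_2^{2d}\le\|X\|_1^{d-1}\|X\|_{d+1}^{d+1}$, and then (11). This gives
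$$(r^3m_r)^d\le C\,\Theta^{d-1}\,r^{2(d-3)}(r^4m_r)^2,$$
that is,
$$m_r\le Cr^{-1}\Theta^{(d-1)/(d-2)}.\tag{17}$$

Now let $\nu$ be uniform on the ball $|\xi|<s_0/16$. By Lemma 5 and Cauchy–Schwarz,
$$\frac1{4N}\le\|A_\nu\|_2^2\le\frac C{V^2}\int_{|\theta|\le s_0/8}|\widehat\chi|^2\,d\theta .$$
Since $N\le CV$, the last integral is at least $cV$. As $|\widehat\chi|\le V$, the region $|\theta|<c'V^{-1/d}$ contributes at most half of this lower bound when $c'$ is small. By Plancherel's theorem and (17),
$$cV\le\sum_{\substack{r\text{ dyadic}\\ c'V^{-1/d}/2\le r\le s_0/4}}m_r\le CV^{1/d}\,\Theta^{(d-1)/(d-2)} .$$
This is the asserted bound. ∎

*Proof of Theorem 3.* If $n\ge D$, then $n\ge D^{\beta_d}$. Otherwise $N\le2D\le2eW$ by (2). Lemmas 10 and 11 then give $n\ge cV^{\beta_d}$, and $V\ge cD$ by (2). In both cases $n\ge c_dD^{\beta_d}$. Apply this at $\lambda=\lambda_k$, where $D\ge k$. ∎
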